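\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\Alg}{\mathscr{A}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Seq}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\jet}{\mathrm{j}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Noncommutative Daubechies Wavelets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smooth compactly supported orthonormal wavelets are constructed for noncommutative groups of shifts. Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group $G$, or more generally a crystallographic group of affine maps of $G$, and let $A$ be any expanding automorphism compatible with $\Gamma$. For every $r$ there are $|\det A|-1$ compactly supported functions of class $C^r$ whose shifts and dilates form an orthonormal basis of $L^2(G)$. They come from a multiresolution analysis with one compactly supported $C^r$ scaling function. The result covers the Heisenberg group and the Euclidean crystallographic groups. The filters are found by a quadratic minimization in the group von Neumann algebra, and are then approximated by finite products of rotations.
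\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the existence of smooth, compactly supported, orthonormal wavelets when the shifts form a noncommutative group. On the real line such wavelets are due to Daubechies \cite{Dau88}, and producing bases of this kind is one of the main purposes of the theory of shift-invariant spaces. For nonseparable dilations of $\R^d$ we refer to \cite{BW99,Bow01,Han03}.

The structure theory of shift-invariant spaces has been carried over to unitary actions of arbitrary discrete groups. Following work on the Heisenberg group \cite{BHM14}, the papers \cite{BHP14,BHPa15} replace the dual group by the group von Neumann algebra, and characterize Riesz and frame systems of shifts through an operator-valued bracket. These results test a given generator. They do not say whether there is a generator with orthonormal shifts which is also smooth, compactly supported and refinable.

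The known constructions achieve some of these properties. On stratified Lie groups, Lemari\'e \cite{Lem89} obtained orthonormal spline wavelets of any finite smoothness, with exponential decay instead of compact support. The Haar bases given by the self-similar tiles of Strichartz \cite{Str92} have compact support but are discontinuous. Lawton \cite{Law00} studied refinable distributions on Lie groups, Geller and Mayeli \cite{GM06} obtained smooth compactly supported wavelet frames, and Auscher and Hyt\"onen \cite{AH13} built H\"older continuous orthonormal bases with exponential decay and no group structure. For crystallographic groups, the multiresolution framework is developed in \cite{GLLWW06,MT11}, Haar bases in \cite{GoM11}, and the filter equations in \cite{BK12}. We know of no earlier construction of compactly supported orthonormal wavelets of arbitrary smoothness on a nonabelian nilpotent group, or for a general crystallographic group.

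The Euclidean tools are not available for this problem. A convolution of refinable functions need not be refinable, so there is no evident analogue of the B-splines. There is no Fej\'er--Riesz factorization, and the group is in general not a product of one-dimensional factors. Finally, completing a low-pass filter to a filter bank meets topological obstructions already for $\Z^d$ \cite{PR03}. We will give a construction that uses none of these tools and avoids the obstructions.

\subsection{Setting}

Let $G$ be a connected, simply connected nilpotent Lie group of positive dimension, with identity $o$. We identify $G$ with its Lie algebra through the exponential map. Then the product is polynomial, automorphisms are linear, and Lebesgue measure is a Haar measure. Lattices of $G$ are finitely generated, and a polynomial vanishing on a lattice is zero (see \cite{CG90} for these facts). The group $G\rtimes\Aut(G)$ acts on $G$ by the affine maps $x\mapsto g\cdot\sigma(x)$, and $\sigma$ is called the linear part of the map.

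\begin{defi}
We call $(\Gamma,A)$ a \emph{dilation pair} on $G$ if
\begin{itemize}
\item[i.] $\Gamma$ is a discrete cocompact subgroup of $G\rtimes F$, for a finite group $F\subset\Aut(G)$;
\item[ii.] $A\in\Aut(G)$ has all its eigenvalues outside the closed unit disc, and $A\Gamma A^{-1}\subset\Gamma$.
\end{itemize}
\end{defi}

We take $F$ to be the group of linear parts of $\Gamma$, so that $AFA^{-1}=F$. The lattice $\Gamma\cap G$ has finite index in $\Gamma$, hence $\Gamma$ is finitely generated and has polynomial growth. Write $e$ for the identity of $\Gamma$ and $\alpha(\gamma)=A\gamma A^{-1}$. Comparing volumes of fundamental domains gives
\[
N:=|\det A|=[\Gamma:\alpha(\Gamma)]\geq2 .
\]
The shifts and the dilation are the unitary operators on $L^2(G)$
\[
\Pi(\gamma)f=f\circ\gamma^{-1},\qquad Df=N^{1/2}f\circ A ,
\]
and they satisfy $\Pi(\gamma)D=D\,\Pi(\alpha(\gamma))$.

There are two basic families of examples. In the first, $F$ is trivial and $\Gamma$ is a lattice acting by left translations. In the second, $G=\R^d$ and $\Gamma$ is a crystallographic group. The case $\Gamma=\Z^d\rtimes F$ gives the wavelets with composite dilations associated to a finite group. By a theorem of Gromov \cite{Gro81}, every expanding map of a compact manifold is topologically conjugate to one induced by a dilation pair, so this is the natural generality for the question.

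On sequences $c:\Gamma\to\C$ we use the regular representations
\[
(\lambda(\gamma)c)(x)=c(\gamma^{-1}x),\qquad(\rho(\gamma)c)(x)=c(x\gamma).
\]
As in \cite{BHPa15}, finite linear combinations of the $\rho(\gamma)$ are called \emph{trigonometric polynomials}. They generate the right von Neumann algebra of $\Gamma$.

\subsection{Results}

Our main result is the following.

\begin{theo}\label{theo:main}
Let $(\Gamma,A)$ be a dilation pair on $G$ and let $r\in\N$. There exist compactly supported functions $\varphi,\psi_1,\dots,\psi_{N-1}\in C^r(G)$ with the following properties.
\begin{itemize}
\item[i.] The system $\{\Pi(\gamma)\varphi\}_{\gamma\in\Gamma}$ is orthonormal. If $V_0$ is its closed span, the spaces $V_j=D^jV_0$ increase with $j\in\Z$, have trivial intersection, and have dense union in $L^2(G)$.
\item[ii.] The system $\{\Pi(\gamma)\psi_i:\gamma\in\Gamma,\ 1\leq i<N\}$ is an orthonormal basis of $V_1\ominus V_0$. Consequently
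\[
\{D^j\Pi(\gamma)\psi_i:\ j\in\Z,\ \gamma\in\Gamma,\ 1\leq i<N\}
\]
is an orthonormal basis of $L^2(G)$.
\item[iii.] Each $\psi_i$ is orthogonal to all polynomials of degree at most $r$.
\end{itemize}
\end{theo}

For example, consider the Heisenberg group $\R^3$ with the product
\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy'),
\]
the lattice $\Z^3$, and $A(x,y,t)=(2x,2y,4t)$. We obtain fifteen compactly supported orthonormal wavelets of any prescribed finite smoothness. In general the dilation need not be diagonalizable, it is not replaced by a power, and $N=2$ is allowed.

The first half of the proof gives a noncommutative version of the interpolating functions of Deslauriers and Dubuc \cite{DD89}.

\begin{theo}\label{theo:cardinal}
Let $(\Gamma,A)$ be a dilation pair with $\Gamma\subset G$, and let $r\in\N$. There are a compactly supported $\phi\in C^r(G)$ and a finitely supported $a:\Gamma\to\C$ such that
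\[
\phi(x)=\sum_{\gamma\in\Gamma}a(\gamma)\phi(\gamma^{-1}Ax),\qquad \phi(o)=1,\qquad \phi=0\ \text{ on }\Gamma\setminus\{o\}.
\]
\end{theo}

In Section \ref{sec:diff} we will define an energy on $\ell_2(\Gamma)$ that measures the distance of a sequence from samples of polynomials. In Section \ref{sec:schemes} we will find an interpolating subdivision scheme that contracts this energy as fast as we need. The scheme minimizes the total cost of many refinement steps and then performs only the first of them. The use of differences to measure smoothness is classical \cite{CDM91}, and refinement by energy minimization appears in \cite{Lem89,Kob96}. The argument that a long finite horizon suffices is borrowed from receding horizon control \cite{GMTT05,GR08}.

After orthonormalization the filter is no longer finite. However, because it comes from an interpolating scheme, it is a column of a unitary matrix generated by rotations. In Section \ref{sec:unitary} we will approximate that matrix by unitary matrices of trigonometric polynomials, without changing its action on polynomial sequences. For $\Gamma=\Z$, the use of the Lie product formula for this purpose goes back to Pressley and Segal \cite{PS86} and, with interpolation conditions, to Lawton \cite{Law04}. Theorem \ref{theo:main} is proved in Section \ref{sec:wavelets}.

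\section{Samples and differences}\label{sec:diff}

In this section we will develop the calculus of finite differences that replaces the study of a filter near the zero frequency.

The constants implied by $\lesssim$ may depend on $G,\Gamma,A,r$ and on objects already fixed. We write $\|\cdot\|$ for $\ell_2$ norms and operator norms, and $\|\cdot\|_2$ for the norm of $L^2(G)$. The norm $\|f\|_{C^k(\Sigma)}$ is the supremum over $\Sigma$ of the left-invariant derivatives of $f$ of order at most $k$, and we omit $\Sigma$ when $\Sigma=G$. On a fixed compact set it is equivalent to the Euclidean $C^k$ norm. We fix a closed ball $\Sigma_0$ with $\Gamma\Sigma_0=G$.

\subsection{Sampling along an orbit}

The stabilizer $\Gamma_o$ of $o$ is a finite group of automorphisms, and $\alpha(\Gamma_o)=\Gamma_o$. For a distribution $\mu$ and an affine map $g$ put $g_*\mu(f)=\mu(f\circ g)$. When $\Gamma_o$ is trivial, in particular for lattices, the next lemma holds with $\mu$ equal to the Dirac mass $\varepsilon_o$.

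\begin{lem}\label{lem:mu}
There is a distribution $\mu$ supported at $o$ such that the distributions $\sigma_*\mu$, $\sigma\in\Gamma_o$, are linearly independent, and their span $\mathcal M$ contains $\varepsilon_o$ and is invariant under $A_*$.
\end{lem}
\begin{proof}
Let $\mathcal D$ be the space of distributions supported at $o$ of order at most $k$. It is dual to the polynomials of degree at most $k$. The linear action of $\Gamma_o$ is faithful, so it has a free orbit. Restricting polynomials to that orbit shows that, for large $k$, $\mathcal D$ contains the regular representation of $\Gamma_o$.

The map $A_*$ permutes the isotypic components of $\mathcal D$. Consider a cycle of this permutation, of length $l$, containing a component $V\otimes Z$ with $V$ irreducible and nontrivial. Here $\dim Z\geq\dim V$. By Schur's lemma $A_*^l$ acts on $V\otimes Z$ as a tensor product $T\otimes T'$. Choose a $T'$-invariant subspace $Z'\subset Z$ with $\dim Z'=\dim V$, and form $\bigoplus_{0\leq i<l}A_*^i(V\otimes Z')$. Let $\mathcal M$ be the sum of $\C\varepsilon_o$ and of these spaces, one for each such cycle. Then $\mathcal M$ is $A_*$-invariant and is isomorphic to the regular representation. Take for $\mu$ a cyclic vector of $\mathcal M$.
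\end{proof}

Increasing $r$ if necessary, we assume that $r\geq1$ and that $\mu$ has order at most $r$. The \emph{samples} of $f\in C^r(G)$ are
\[
Mf(\gamma)=\mu(f\circ\gamma),\qquad\gamma\in\Gamma ,
\]
and $M\Pi(\gamma)=\lambda(\gamma)M$. Since $A_*\mu$ is also cyclic in $\mathcal M$, we have $A_*\mu=\sum_{\sigma\in\Gamma_o}b(\sigma)\sigma_*\mu$ with $b$ invertible in the group algebra of $\Gamma_o$. Therefore
\begin{equation}\label{eq:R}
M(f\circ A)=RMf,\qquad\text{where}\quad Rc(\gamma)=\sum_{\sigma\in\Gamma_o}b(\sigma)\,c(\alpha(\gamma)\sigma).
\end{equation}
Using $\alpha(\Gamma_o)=\Gamma_o$ we get, for all $m\geq1$,
\begin{equation}\label{eq:Rm}
R^mc=B_m(c\circ\alpha^m),
\end{equation}
with $B_m$ invertible in the span of $\rho(\Gamma_o)$. For a lattice, $Mf$ is the restriction of $f$ to $\Gamma$ and $Rc=c\circ\alpha$.

\subsection{Polynomial sequences and a weighted algebra}

Choose $1<\kappa\leq\Lambda$ such that $\|A^{-j}\|\lesssim\kappa^{-j}$ and $\|A^j\|\lesssim\Lambda^j$ for $j\geq0$. Then choose an integer $K>r$ such that
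\begin{equation}\label{eq:K}
\theta N\kappa^{-2K}<1,\qquad\text{where }\theta=4\Lambda^{2r}.
\end{equation}
Let $\Pol$ be the span of the left translates of the polynomials of degree less than $K$. It is finite dimensional and invariant under all affine maps. The map $M$ is injective on $\Pol$, because $\varepsilon_o\in\mathcal M$ implies that $MP$ determines $P$ on the lattice $\Gamma\cap G$. The space $\Seq=M\Pol$ is $\lambda$-invariant.

Since $M1(e)=\mu(1)\neq0$, there is a finite set $Y\subset\Gamma$ containing $e$ such that restriction is a bijection from $\Seq$ onto $\C^Y$. Let $\ell_y=ML_y$, with $L_y\in\Pol$, be the elements of $\Seq$ satisfying $\ell_y(y')=\delta_{y,y'}$ on $Y$. By left invariance,
\begin{equation}\label{eq:lagrange}
q(x\gamma)=\sum_{y\in Y}q(xy)\,\ell_y(\gamma),\qquad q\in\Seq,\quad x,\gamma\in\Gamma .
\end{equation}
In particular the span $\W$ of all right translates of $\Seq$ is finite dimensional.

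Let $|\gamma|$ be the word length for a finite symmetric generating set $\Xi$. The coefficients of $P\circ\gamma$ grow polynomially in $|\gamma|$ for each $P\in\Pol$. So we can fix $s\geq1$ such that $|q(\gamma)|\lesssim(1+|\gamma|)^{s-1}$ for each $q\in\W$. Put $w(\gamma)=(1+|\gamma|)^s$ and
\[
\Alg=\Big\{T=\sum_{\gamma}t(\gamma)\rho(\gamma)\ :\ \|T\|_w=\sum_\gamma|t(\gamma)|\,w(\gamma)<\infty\Big\}.
\]
This is a Banach $*$-algebra in which trigonometric polynomials are dense. It acts on $\ell_2(\Gamma)$, and also on the space of sequences that are $O(w)$, where it preserves $\W$. We norm $M_n(\Alg)$ in the same way, with matrices $t(\gamma)$.

The following form of Wiener's lemma is known, see \cite{Hul72,Pyt73}. We include the short proof.

\begin{lem}\label{lem:wiener}
If $T\in M_n(\Alg)$ is positive and invertible on $\ell_2(\Gamma)^n$, then $T^{-1}$ and $T^{\pm1/2}$ belong to $M_n(\Alg)$ and depend continuously on $T$.
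\end{lem}
\begin{proof}
For any nonzero $T\in M_n(\Alg)$ put $\|T\|_1=\sum_\gamma\|t(\gamma)\|$. From $w(xy)\lesssim w(x)+w(y)$ we get $\|T^2\|_w\lesssim\|T\|_1\|T\|_w$. Let $d$ be the degree of growth of $\Gamma$. Since $\|t(\gamma)\|\leq\|T\|$, for all $u\geq1$ we have $\|T\|_1\lesssim u^d\|T\|+u^{-s}\|T\|_w$. Optimizing in $u$ gives
\[
\|T^2\|_w\lesssim\|T\|^{\eta}\,\|T\|_w^{2-\eta},\qquad\eta=s/(d+s).
\]
Apply this to $T^k$, take $k$-th roots and let $k\to\infty$. It follows that the spectral radius of $T$ in $M_n(\Alg)$ is at most $\|T\|$.

If $T$ is positive and invertible we may rescale so that $\|\Id-T\|<1$. The binomial series in $\Id-T$ for the three powers then converge in $M_n(\Alg)$, locally uniformly in $T$.
\end{proof}

For $m\geq1$ choose representatives $k_1=e,k_2,\dots,k_{N^m}$ of the cosets $\alpha^m(\Gamma)k$. The \emph{polyphase components} of order $m$ of a sequence $c$ are the sequences $\gamma\mapsto c(\alpha^m(\gamma)k_i)$. They identify $\ell_2(\Gamma)$ with $\ell_2(\Gamma)^{N^m}$. A subgroup of finite index is undistorted, so $k_iy=\alpha^m(y')k_j$ implies $|y'|\lesssim1+|y|$. Hence, in these coordinates, each $T\in\Alg$ becomes a matrix in $M_{N^m}(\Alg)$ that depends continuously on $T$.

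\begin{defi}
A \emph{scheme} is a column $S=(S_1,\dots,S_N)\in\Alg^N$. We regard it as the operator which sends $c$ to the sequence whose polyphase components of order one are $S_1c,\dots,S_Nc$. It is \emph{finite} if all $S_i$ are trigonometric polynomials.
\end{defi}

A scheme satisfies $S\lambda(\gamma)=\lambda(\alpha(\gamma))S$ and $S^*S=\sum_iS_i^*S_i\in\Alg$. If $T,T'\in\Alg$, then $TST'$ is again a scheme.

\subsection{The energy of a sequence}

By \eqref{eq:lagrange}, the trigonometric polynomials
\[
\Delta_\gamma=\rho(\gamma)-\sum_{y\in Y}\ell_y(\gamma)\rho(y)
\]
annihilate $\Seq$, and $\Delta_e=0$. We define the \emph{energy} of $c$ and the associated seminorm by
\[
E(c)=|c|_E^2=\sum_{z\in\Xi Y}\|\Delta_zc\|^2 .
\]
Clearly $|c|_E\lesssim\|c\|$. The energy controls every operator that annihilates $\Seq$.

\begin{lem}\label{lem:division}
Let $T=\sum t(\gamma)\rho(\gamma)\in\Alg$ satisfy $\sum_\gamma t(\gamma)q(\gamma)=0$ for all $q\in\Seq$. Then
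\[
\|Tc\|\lesssim\|T\|_w\,|c|_E\qquad\forall\,c\in\ell_2(\Gamma).
\]
\end{lem}
\begin{proof}
For $\xi\in\Xi$, identity \eqref{eq:lagrange} applied to each $\ell_{y'}$ gives
\[
\Delta_{\xi\gamma}=\rho(\xi)\Delta_\gamma+\sum_{y\in Y}\ell_y(\gamma)\Delta_{\xi y}.
\]
Thus $\|\Delta_{\xi\gamma}c\|\leq\|\Delta_\gamma c\|+C(1+|\gamma|)^{s-1}|c|_E$. By induction on $|\gamma|$ we get $\|\Delta_\gamma c\|\lesssim w(\gamma)|c|_E$. The hypothesis, used with $q=\ell_y$, shows that $T=\sum_\gamma t(\gamma)\Delta_\gamma$.
\end{proof}

\begin{lem}\label{lem:interp}
There is $\chi\in C_c^\infty(G)$ such that the operator $\I c=\sum_\gamma c(\gamma)\Pi(\gamma)\chi$ satisfies $M\I c=c$ for all $c$, and $\I MP=P$ for all $P\in\Pol$.
\end{lem}
\begin{proof}
Take $\vartheta\in C_c^\infty(G)$ with $\sum_\gamma\Pi(\gamma)\vartheta=1$, and put
\[
\I_0c=\sum_{\gamma\in\Gamma}\Pi(\gamma)\Big(\vartheta\sum_{y\in Y}c(\gamma y)L_y\Big).
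\]
If $c=MP$, the inner sum equals $P\circ\gamma$. So $\I_0MP=P$. By Lemma \ref{lem:mu} there is a smooth $\chi_1$, supported near $o$, with $M\chi_1=\delta_e$. Put $\I_1c=\sum_\gamma c(\gamma)\Pi(\gamma)\chi_1$. Then $\I=\I_0+\I_1(\Id-M\I_0)$ has the required form and properties.
\end{proof}

The next lemma says that the samples of a smooth function on a fine grid have very small energy.

\begin{lem}\label{lem:taylor}
Let $\Sigma$ be a sufficiently large closed ball, and for $f\in C^\infty(G)$ put
\[
\osc(f)^2=\sum_{\gamma\in\Gamma}\ \inf_{P\in\Pol}\|f\circ\gamma-P\|^2_{C^K(\Sigma)} .
\]
\begin{itemize}
\item[i.] $\osc(\I c)\lesssim|c|_E$ for all $c\in\ell_2(\Gamma)$.
\item[ii.] If $j\geq0$ and $f_j=f\circ A^{-j}$, then
\[
|Mf_j|_E+\|f_j-\I Mf_j\|_2\lesssim N^{j/2}\kappa^{-Kj}\,\osc(f).
\]
\end{itemize}
\end{lem}
\begin{proof}
To prove $i.$, take $P_\gamma=\sum_yc(\gamma y)L_y$. Then $(\I c)\circ\gamma-P_\gamma$ is the image under $\I$ of the sequence $z\mapsto(\Delta_zc)(\gamma)$. Only a fixed finite set of $z$ contributes on $\Sigma$, so the claim follows from Lemma \ref{lem:division}.

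To prove $ii.$, consider the functionals $\nu(u)=(\Delta_zMu)(e)$ for $z\in\Xi Y$, and $\nu(u)=(u-\I Mu)(x)$ for $x\in\Sigma_0$. They annihilate $\Pol$, and they satisfy $|\nu(u)|\lesssim\|u\|_{C^r(\Sigma_1)}$ for a fixed ball $\Sigma_1$ centered at $o$. It suffices to show, uniformly in $\nu$, that
\begin{equation}\label{eq:nu}
\sum_{\gamma}|\nu(f\circ A^{-j}\gamma)|^2\lesssim N^j\kappa^{-2Kj}\osc(f)^2 .
\end{equation}
Given $\gamma$, choose $\gamma'\in\Gamma$ with $A^{-j}\gamma o\in\gamma'\Sigma_0$. Then $A^{-j}\gamma=\gamma'gA^{-j}$, where $g\in G\rtimes F$ and $go\in\Sigma_0$. These $g$ range over a compact set, so we can choose $\Sigma$ containing all the sets $gA^{-j}\Sigma_1$.

For $P\in\Pol$ let $v=(f\circ\gamma'-P)\circ gA^{-j}$. The Euclidean derivatives of $v$ of order $K$ are $\lesssim\kappa^{-Kj}\|f\circ\gamma'-P\|_{C^K(\Sigma)}$ on $\Sigma_1$. The Taylor polynomial of $v$ of degree $K-1$ lies in $\Pol$. Subtracting it, we obtain
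\[
|\nu(f\circ A^{-j}\gamma)|=|\nu(v)|\lesssim\kappa^{-Kj}\|f\circ\gamma'-P\|_{C^K(\Sigma)}.
\]
Finally, each $\gamma'$ is chosen for $\lesssim N^j$ elements $\gamma$. Indeed, the corresponding sets $\gamma\Sigma_0$ have bounded overlap and lie in $A^j\gamma'\Sigma_2$, for a fixed compact set $\Sigma_2$. This proves \eqref{eq:nu}.
\end{proof}

\begin{lem}\label{lem:poincare}
For all $c\in\ell_2(\Gamma)$ we have $\|c\|\lesssim|c|_E+\|Rc\|$.
\end{lem}
\begin{proof}
The formula $S^0c=M((\I c)\circ A^{-1})$ defines a finite scheme. By \eqref{eq:R} and Lemma \ref{lem:interp}, the operator $\Id-S^0R$ annihilates $\Seq$. It commutes with $\lambda(\alpha(\Gamma))$. Hence the value of $c-S^0Rc$ at $\alpha(\gamma)k_i$ is $\sum_yt_i(y)c(\alpha(\gamma)y)$, where $t_i$ is finitely supported and satisfies the hypothesis of Lemma \ref{lem:division}. That lemma gives $\|c-S^0Rc\|\lesssim|c|_E$.
\end{proof}

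\section{Regular subdivision schemes}\label{sec:schemes}

In this section we will show that a scheme which contracts the energy fast enough has smooth limit functions, and that such a scheme exists.

\begin{defi}
A scheme $S$ is \emph{regular} if
\begin{itemize}
\item[i.] $SMP=M(P\circ A^{-1})$ for all $P\in\Pol$;
\item[ii.] there are $\beta<\Lambda^{-r}$ and a seminorm $|\cdot|_*$ on $\ell_2(\Gamma)$, equivalent to $|\cdot|_E$, such that $|Sc|_*\leq\beta|c|_*$ for all $c$.
\end{itemize}
\end{defi}

\begin{lem}\label{lem:stable}
Let $S$ be regular. Every scheme $S'$ that agrees with $S$ on $\Seq$ and is close enough to $S$ in $\Alg^N$ is regular.
\end{lem}
\begin{proof}
Applying Lemma \ref{lem:division} to each $S_i'-S_i$ gives
\[
|(S'-S)c|_*\lesssim\|(S'-S)c\|\lesssim\max_i\|S'_i-S_i\|_w\,|c|_* . \qedhere
\]
\end{proof}

\subsection{Limit functions}

\begin{prop}\label{prop:limit}
Let $S$ be regular. For every $c\in\ell_2(\Gamma)$ the limit
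\[
J_Sc=\lim_{n\to\infty}(\I S^nc)\circ A^n
\]
exists in $L^2(G)$ and in the norm $\|\cdot\|_{C^r}$. The operator $J_S:\ell_2(\Gamma)\to L^2(G)$ is bounded, and
\begin{equation}\label{eq:J}
J_S\lambda(\gamma)=\Pi(\gamma)J_S,\qquad J_Sc=(J_SSc)\circ A,\qquad\|J_Sc-\I c\|_2\lesssim|c|_E .
\end{equation}
If $RS=\Id$, then $MJ_S=\Id$.
\end{prop}
\begin{proof}
Put $Qc=(\I Sc)\circ A-\I c$. This operator intertwines $\lambda$ with $\Pi$ and annihilates $\Seq$. Let $x\in\Sigma_0$, and let $X$ be a product of at most $r$ vector fields from a fixed left-invariant basis. Then
\[
X\big((Qc)\circ\gamma\big)(x)=\sum_yt(y)\,c(\gamma y).
\]
Here $t$ depends only on $x$ and $X$, the sum $\sum|t|w$ is uniformly bounded, and $t$ satisfies the hypothesis of Lemma \ref{lem:division}. Taking a supremum over $x$, or integrating in $x$, we get
\[
\|Qc\|_{C^r}+\|Qc\|_2\lesssim|c|_E .
\]
The difference of two consecutive terms in the definition of $J_Sc$ is $(QS^nc)\circ A^n$. Its $L^2$ norm is $\lesssim\beta^n|c|_E$, and its $C^r$ norm is $\lesssim(\Lambda^r\beta)^n|c|_E$. This proves convergence, boundedness and the estimate in \eqref{eq:J}. The two identities in \eqref{eq:J} follow from the definition.

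If $RS=\Id$, then \eqref{eq:R} gives $M((\I S^nc)\circ A^n)=R^nS^nc=c$. We can pass to the limit because $\mu$ has order at most $r$.
\end{proof}

\begin{lem}\label{lem:support}
Let $S$ be a finite scheme. There is a compact set $\Sigma_S$ with the following property. For every trigonometric polynomial $T$, the function $(\I TS^n\delta_e)\circ A^n$ is supported in $\Sigma_S$ for all large $n$.
\end{lem}
\begin{proof}
Give $G$ a left-invariant Riemannian metric that is also $F$-invariant. Then $G\rtimes F$ acts by isometries, and $A^{-j}$ has Lipschitz constant $\lesssim\kappa^{-j}$. Let $Z$ be the support of $S\delta_e$. Each $\gamma$ in the support of $S^n\delta_e$ satisfies
\[
A^{-n}\gamma=A^{-1}z_1A^{-1}z_2\cdots A^{-1}z_n\qquad\text{for some }z_i\in Z .
\]
The $i$-th partial product is an isometry composed with $A^{-i}$. Summing a geometric series, we see that the points $A^{-n}\gamma o$ stay in a bounded set independent of $n$. The function in the statement is supported in the union of the sets $A^{-n}\gamma\Sigma'$, where $\Sigma'$ is a compact set containing $o$ and depending only on $T$. These sets have diameter $\lesssim\kappa^{-n}$.
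\end{proof}

\subsection{A variational construction}

\begin{prop}\label{prop:exists}
There is a finite regular scheme $S$ with $RS=\Id$.
\end{prop}
\begin{proof}
A \emph{chain} is a finite or infinite sequence $c_0,c_1,\dots$ in $\ell_2(\Gamma)$ with $Rc_{j+1}=c_j$. Its \emph{cost} is $\sum_j\theta^jE(c_j)$. Let $E_m(c)$ be the infimum of the costs of the chains $c_0,\dots,c_m$ with $c_0=c$. Then $E_m^{1/2}$ is a seminorm.

\emph{Step 1: chains of bounded cost.} By \eqref{eq:R}, the sequences $c_j=M((\I c)\circ A^{-j})$ form an infinite chain starting at $c$. By Lemma \ref{lem:taylor} and \eqref{eq:K}, its cost is at most $C_0E(c)$, for a constant $C_0$. Thus
\[
E\leq E_m\leq C_0E\qquad\forall\,m .
\]

\emph{Step 2: the horizon.} Fix an integer $m\geq C_0$. We claim that
\begin{equation}\label{eq:horizon}
E_m\leq2E_{m-1}.
\end{equation}
If a chain $c_0,\dots,c_{m-1}$ has cost $v$, then $\theta^jE(c_j)\leq v/m$ for some $j$. Keep $c_0,\dots,c_j$, and continue with the chain of Step 1 that starts at $c_j$. The new chain has cost at most $v+C_0v/m\leq2v$. This proves \eqref{eq:horizon}.

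\emph{Step 3: the minimizer.} A chain $c_0,\dots,c_m$ is determined by $x=c_m$. Its cost is $\langle\Omega x,x\rangle$, where
\[
\Omega=\sum_{j=0}^m\theta^j\sum_{z\in\Xi Y}(\Delta_zR^{m-j})^*(\Delta_zR^{m-j}).
\]
In polyphase coordinates of order $m$, $\Omega$ is a matrix of trigonometric polynomials. Write $x=(x',x'')$, where $x'=x\circ\alpha^m$ is the first component, and split $\Omega$ into blocks $\Omega_{ab}$ accordingly. By \eqref{eq:Rm}, the condition $c_0=c$ means $x'=B_m^{-1}c$.

If $x'=0$, then $c_0=0$, and $m$ applications of Lemma \ref{lem:poincare} give $\|x\|^2\lesssim\langle\Omega x,x\rangle$. So $\Omega_{22}$ is positive and invertible, and its inverse has entries in $\Alg$ by Lemma \ref{lem:wiener}. The optimal chain therefore has last term
\[
Xc=\big(B_m^{-1}c,\ -\Omega_{22}^{-1}\Omega_{21}B_m^{-1}c\big).
\]
We let $Sc=R^{m-1}Xc$ be its term $c_1$. Then $S$ is a scheme and $RS=\Id$.

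\emph{Step 4: regularity.} The terms $c_1,\dots,c_m$ of the optimal chain form a chain starting at $Sc$. Hence $E_m(c)\geq\theta E_{m-1}(Sc)$. Together with \eqref{eq:horizon} this gives
\[
E_m(Sc)\leq\frac2\theta\,E_m(c)=\frac12\Lambda^{-2r}E_m(c).
\]
Now let $P\in\Pol$ and $x=M(P\circ A^{-m})$. Every $R^{m-j}x$ lies in $\Seq$, so $\Omega x=0$. Also $R^mx=MP$. Since $\Alg$ acts on sequences that are $O(w)$, the equation $\Omega_{21}x'+\Omega_{22}x''=0$ can be solved for $x''$, and it gives $x=XMP$. Thus $SMP=R^{m-1}x=M(P\circ A^{-1})$, and $S$ is regular.

\emph{Step 5: truncation.} The identity $RS=\Id$ says that $S_1=B_1^{-1}$, which is a trigonometric polynomial. Restriction to $\W$ is a continuous linear map from $\Alg$ to a finite dimensional space. So each of $S_2,\dots,S_N$ is a limit of trigonometric polynomials having the same restriction to $\W$. By Lemma \ref{lem:stable}, close approximations of this kind give a finite regular scheme with the same first entry.
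\end{proof}

From now on $S$ denotes the scheme of Proposition \ref{prop:exists}, and $\phi=J_S\delta_e$. By Proposition \ref{prop:limit} and Lemma \ref{lem:support}, $\phi$ is compactly supported and of class $C^r$, and $J_Sc=\sum_\gamma c(\gamma)\Pi(\gamma)\phi$.

\begin{proof}[Proof of Theorem \ref{theo:cardinal}]
Take $a=S\delta_e$. The refinement equation is the second identity in \eqref{eq:J}, and the interpolation property is $M\phi=\delta_e$.
\end{proof}

Let $\Gr=J_S^*J_S$ be the Gram operator of the shifts of $\phi$. By \cite[Theorem 2]{BHPa15} this is the bracket $[\phi,\phi]$.

\begin{lem}\label{lem:gram}
The operator $\Gr$ is a positive invertible trigonometric polynomial, and
\[
S^*\Gr S=N\Gr .
\]
\end{lem}
\begin{proof}
The operator $\Gr$ commutes with $\lambda$, and $\phi$ has compact support. So $\Gr$ is a trigonometric polynomial. The identity follows from $J_Sc=(J_SSc)\circ A$.

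The restrictions of the functions $J_Sc$ to the unit ball $\mathcal B$ form a finite dimensional space of $C^r$ functions. On this space $\mu$ is bounded by the $L^2(\mathcal B)$ norm. Since $c=MJ_Sc$, we get $|c(\gamma)|\lesssim\|J_Sc\|_{L^2(\gamma\mathcal B)}$. The sets $\gamma\mathcal B$ have bounded overlap, so $\|c\|\lesssim\|J_Sc\|_2$.
\end{proof}

\section{Unitary matrices of trigonometric polynomials}\label{sec:unitary}

By Lemmas \ref{lem:wiener} and \ref{lem:gram}, the orthonormalized filter
\begin{equation}\label{eq:h}
h=N^{-1/2}\,\Gr^{1/2}S\,\Gr^{-1/2}
\end{equation}
is a column in $\Alg^N$ with $h^*h=\Id$. We call such columns \emph{unit columns}, and we write $\mathbf e=(\Id,0,\dots,0)$. In this section we will complete $h$ to a unitary matrix and then make that matrix finite.

For a column $b\in\Alg^{N-1}$ put
\[
X_b=\begin{pmatrix}0&-b^*\\ b&0\end{pmatrix}\in M_N(\Alg).
\]
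Let $\U$ be the group of unitary matrices generated by all the $\exp X_b$. We call $X_b$ \emph{elementary} if $b$ has only one nonzero entry, of the form $\zeta\rho(\gamma)$ with $\zeta\in\C$. In that case $X_b^3=-|\zeta|^2X_b$, so $\exp X_b$ is a quadratic polynomial in $X_b$. Therefore the subgroup $\U_0$ generated by the exponentials of elementary matrices consists of matrices of trigonometric polynomials.

\subsection{Completion of the filter}

\begin{prop}\label{prop:complete}
There is $U\in\U$ with $U\mathbf e=h$.
\end{prop}
\begin{proof}
Let $u\in\Alg$ be unitary. On the first two coordinates we have
\[
\exp\frac\pi2\begin{pmatrix}0&-u\\u^*&0\end{pmatrix}\,\exp\frac\pi2\begin{pmatrix}0&\Id\\-\Id&0\end{pmatrix}=\begin{pmatrix}u&0\\0&u^*\end{pmatrix}.
\]
Hence $\mathbf eu\in\U\mathbf e$.

Next let $v=(v_1,v')$ be a unit column close to $\mathbf e$. Then $u=v_1(v_1^*v_1)^{-1/2}$ is a unitary element of $\Alg$ close to $\Id$. With $a=v'u^*$ we have
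\[
vu^*=\big((\Id-a^*a)^{1/2},\,a\big).
\]
Put $b=a\,f(a^*a)$, where $f(z)=\arcsin(\sqrt z)/\sqrt z$ is given by its power series. Summing the exponential series gives $(\exp X_b)\mathbf e=vu^*$. Thus $v=(\exp X_b)\mathbf eu\in\U\mathbf e$.

It follows that the orbit $\U\mathbf e$ is open in the set of unit columns. It is also closed: if $U_n\mathbf e\to v$ with $U_n\in\U$ and $v_n=U_n\mathbf e$, the construction below moves $v_n$ to $v$ inside the orbit for large $n$. For our purpose it is more convenient to argue along paths, as follows.

Let $v(t)$, $0\leq t\leq1$, be a continuous path of unit columns. The projections $p(t)=v(t)v(t)^*$ vary continuously in $M_N(\Alg)$, and so do the matrices
\[
Z(t,t')=v(t')v(t)^*+(\Id-p(t'))(\Id-p(t)).
\]
We have $Z(t,t)=\Id$. Fix $t_0$, suppose that $v(t_0)=U_0\mathbf e$ with $U_0\in\U$, and let $t$ be close to $t_0$. Then $U_0^{-1}v(t)$ is close to $\mathbf e$, so $v(t)\in\U\mathbf e$. Thus the set $\mathcal T$ of those $t$ with $v(t)\in\U\mathbf e$ is open. To see that $\mathcal T$ is closed, observe that for $t'$ near $t$ the unitary part $\widetilde Z$ of $Z(t,t')$ is close to $\Id$ and sends $v(t)$ to $v(t')$. Indeed $Z^*Z$ commutes with $p(t)$ and fixes $v(t)$. Hence the path can be lifted: $v(t)=W(t)v(0)$, with $W(t)$ a continuous path of unitary matrices in $M_N(\Alg)$ and $W(0)=\Id$.

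Assume $v(0)\in\U\mathbf e$. We need to know that $\U$ is normalized by $W(t)$, so let us identify $\U$ more precisely. Let $\mathfrak u$ be the closed real Lie algebra generated by the $X_b$. Rather than use it directly, we enlarge nothing and use a time reversal. Choose a unitary $W_0\in\U$ with $v(0)=W_0\mathbf e$, and put $\widetilde W(t)=W(t)W_0$, so that $v(t)=\widetilde W(t)\mathbf e$. The path $\widetilde W$ is compact, so the norms of $\widetilde W(t)^{\pm1}$ in $M_N(\Alg)$ are bounded. Choose $0=t_0<\dots<t_n=1$ so fine that every column $\widetilde W(t_i)^{-1}v(t_{i+1})$ is close to $\mathbf e$. By the previous paragraph it equals $U_i\mathbf e$, with $U_i\in\U$ as close to $\Id$ as we wish. Thus $\widetilde W(t_i)^{-1}\widetilde W(t_{i+1})=U_iC_i$, where $C_i$ is a unitary matrix fixing $\mathbf e$, that is, $C_i=\mathrm{diag}(\Id,C_i')$. Such matrices normalize $\U$, because $C_iX_bC_i^{-1}=X_{C_i'b}$. Therefore
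\[
\widetilde W(1)=W_0\,U_0C_0\,U_1C_1\cdots U_{n-1}C_{n-1}=UC
\]
with $U\in\U$ and $C\mathbf e=\mathbf e$. Hence $v(1)=U\mathbf e$. We have shown that a unit column joined by a path to $\U\mathbf e$ belongs to $\U\mathbf e$.

It remains to find such a path for $h$. By Lemma \ref{lem:wiener}, the map $v\mapsto v(v^*v)^{-1/2}$ is continuous on the columns that are bounded below as operators on $\ell_2(\Gamma)$, so a path among those columns is enough. The path
\[
u_tSu_t^{-1},\qquad u_t=(1-t)\Id+t\Gr^{1/2},
\]
joins $S$ to $N^{1/2}h$. The path $(S_1,tS_2,\dots,tS_N)$ joins $S$ to $\mathbf eS_1$. All these columns are bounded below, because $S_1=B_1^{-1}$ is invertible. The normalization of $\mathbf eS_1$ is $\mathbf eu$ with $u$ unitary, and this lies in $\U\mathbf e$.
\end{proof}

\subsection{Approximation with fixed jets}

For $T\in M_N(\Alg)$ let $\jet(T)$ be its action on the finite dimensional space $\W^N$. The map $\jet$ is a continuous algebra homomorphism. When $\Gamma=\Z$ it records the first derivatives of the symbol of $T$ at the zero frequency.

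\begin{prop}\label{prop:approx}
Every $U\in\U$ is the limit in $M_N(\Alg)$ of a sequence $U_n\in\U_0$ with $\jet(U_n)=\jet(U)$.
\end{prop}
\begin{proof}
The matrices with this property form a group, so we may assume that $U=\exp X_b$. The map $b\mapsto\jet(X_b)$ is continuous, real linear and of finite rank. Hence $b$ is a limit of columns $b'$ of trigonometric polynomials with $\jet(X_{b'})=\jet(X_b)$. So we may also assume that $X_b=X_1+\dots+X_k$ with each $X_i$ elementary.

Let $\mathfrak l$ be the real span of the operators $\jet(VXV^{-1})$, with $V\in\U_0$ and $X$ elementary. For such $V$ and $X$, the group $\exp(tVXV^{-1})$ lies in $\U_0$, and conjugation by $\jet(\U_0)$ preserves $\mathfrak l$. Differentiating in $t$ shows that $\mathfrak l$ is a Lie algebra. Let $L$ be the corresponding connected Lie subgroup of $GL(\W^N)$, with its Lie group topology.

By the Lie product formula, the matrices
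\[
T_n=\big(\exp(X_1/n)\cdots\exp(X_k/n)\big)^n\in\U_0
\]
converge to $U$ in $M_N(\Alg)$. The same formula in $L$ shows that $\jet(T_n)\to\jet(U)$ in $L$.

Choose matrices $Y_1,\dots,Y_l$ of the form $VXV^{-1}$ whose jets are a basis of $\mathfrak l$, and put
\[
\Phi(t)=\exp(t_1Y_1)\cdots\exp(t_lY_l)\in\U_0,\qquad t\in\R^l .
\]
Then $\jet\circ\Phi$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of the identity of $L$. For large $n$ we can therefore solve $\jet(\Phi(t^{(n)}))=\jet(T_n)^{-1}\jet(U)$, with $t^{(n)}\to0$. The matrices $U_n=T_n\Phi(t^{(n)})$ have the required properties.
\end{proof}

\section{Orthonormal wavelets}\label{sec:wavelets}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $U$ be given by Proposition \ref{prop:complete}. By Proposition \ref{prop:approx}, take $U'\in\U_0$ close to $U$ with $\jet(U')=\jet(U)$. Denote its columns by $h',g_1,\dots,g_{N-1}$. They are finite schemes. Since $U'$ is unitary, the sequences
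\begin{equation}\label{eq:onb}
h'\delta_\gamma,\quad g_1\delta_\gamma,\quad\dots,\quad g_{N-1}\delta_\gamma\qquad(\gamma\in\Gamma)
\end{equation}
form an orthonormal basis of $\ell_2(\Gamma)$.

Put $S'=N^{1/2}\Gr^{-1/2}h'\Gr^{1/2}$. By \eqref{eq:h},
\[
S'-S=N^{1/2}\Gr^{-1/2}(h'-h)\Gr^{1/2}.
\]
This scheme annihilates $\Seq$, because $\Gr^{1/2}\Seq\subset\W$ and $h'$ agrees with $h$ on $\W$. By Lemma \ref{lem:stable}, $S'$ is regular if $U'$ is close enough to $U$. We fix such a $U'$ and define
\[
\Theta=J_{S'}\Gr^{-1/2},\qquad\varphi=\Theta\delta_e,\qquad\psi_i=D\Theta g_i\delta_e .
\]
These functions are of class $C^r$ by Proposition \ref{prop:limit}.

\emph{Orthonormality.} By \eqref{eq:J}, $\|(J_S-\I)S'^nc\|_2\lesssim|S'^nc|_E\to0$. Hence $J_{S'}c$ is also the $L^2$ limit of $(J_SS'^nc)\circ A^n$. Since $h'^*h'=\Id$, we have $S'^*\Gr S'=N\Gr$, and so
\[
\|(J_SS'^nc)\circ A^n\|_2^2=N^{-n}\langle\Gr S'^nc,S'^nc\rangle=\langle\Gr c,c\rangle .
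\]
Thus $\Theta$ is an isometry. It intertwines $\lambda$ with $\Pi$, so the shifts of $\varphi$ are orthonormal and $V_0$ is the range of $\Theta$. The second identity in \eqref{eq:J} reads $\Theta=D\Theta h'$. Therefore
\[
\Pi(\gamma)\varphi=D\Theta h'\delta_\gamma,\qquad\Pi(\gamma)\psi_i=D\Theta g_i\delta_\gamma .
\]
These functions are the images of the basis \eqref{eq:onb} under the unitary map $D\Theta:\ell_2(\Gamma)\to V_1$. So $V_0\subset V_1$, and the shifts of the $\psi_i$ are an orthonormal basis of $V_1\ominus V_0$.

\emph{Compact support.} By the definitions of $J_{S'}$ and $S'$,
\[
\varphi=\lim_{n\to\infty}D^n\,\I\,\Gr^{-1/2}h'^n\delta_e\quad\text{in }L^2(G),\qquad\text{and}\qquad\|h'^n\delta_e\|=1 .
\]
Given $\epsilon>0$, replace $\Gr^{-1/2}$ by a trigonometric polynomial at distance at most $\epsilon$ in operator norm. Each term of the sequence changes by at most $\|\I\|\epsilon$ in $L^2(G)$. By Lemma \ref{lem:support}, the new terms are eventually supported in a compact set $\Sigma_{h'}$ that does not depend on $\epsilon$. Hence $\varphi$ vanishes outside $\Sigma_{h'}$. Each $\psi_i$ is a finite combination of the functions $D\Pi(\gamma)\varphi$, so it also has compact support.

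\emph{Intersection.} Let $f\in C_c(G)$ and $j\leq0$. The number of functions $D^j\Pi(\gamma)\varphi$ whose support meets that of $f$ is bounded independently of $j$, and each of them is bounded by $N^{j/2}\|\varphi\|_\infty$. So the projection of $f$ onto $V_j$ tends to zero as $j\to-\infty$. Hence $\bigcap_jV_j=\{0\}$.

\emph{Union.} Let $f\in C_c^\infty(G)$ and $j\geq0$, and put $c_j=M(f\circ A^{-j})\in\ell_2(\Gamma)$. The function $(J_{S'}c_j)\circ A^j$ belongs to $V_j$. By Lemma \ref{lem:taylor} and \eqref{eq:J},
\begin{equation}\label{eq:jackson}
\mathrm{dist}(f,V_j)\leq N^{-j/2}\|f\circ A^{-j}-J_{S'}c_j\|_2\lesssim\kappa^{-Kj}\osc(f).
\end{equation}
Thus $\bigcup_jV_j$ is dense, which completes the proof of $i.$ and $ii.$

\emph{Vanishing moments.} Let $P$ have degree at most $r$, and let $\omega\in C_c^\infty(G)$ equal $1$ near $o$. The functions $f_j=\omega\cdot(P\circ A^j)$ satisfy $\osc(f_j)\lesssim\Lambda^{rj}$. For large $j$,
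\[
\langle f_j,D^j\psi_i\rangle=N^{-j/2}\int_GP\,\overline{\psi_i}.
\]
Since $D^j\psi_i$ is a unit vector orthogonal to $V_j$, estimate \eqref{eq:jackson} gives
\[
\Big|\int_GP\,\overline{\psi_i}\Big|\lesssim\big(N^{1/2}\Lambda^r\kappa^{-K}\big)^j .
\]
The right hand side tends to zero by \eqref{eq:K}. This proves $iii.$
\end{proof}

\begin{rem}
If $\Gamma_o$ is trivial, in particular if $\Gamma$ is a lattice, every step can be carried out with real scalars. So $\varphi$ and the $\psi_i$ can then be chosen real valued.
\end{rem}

\begin{rem}
The proof gives no useful bound for the size of the supports. We do not know whether their diameter can grow linearly in $r$, as it does for the wavelets of \cite{Dau88}.
\end{rem}

\end{document}
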